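\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{booktabs,enumitem,xcolor,mdframed}
\usepackage[colorlinks,citecolor=blue,linkcolor=red!60!black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\vec}{\mathbf}
\newenvironment{wrapper}{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20]}{\end{mdframed}}

\title{Aging Local Search,\\ and Submodular Matroid Intersection Beyond One Half}
\author{Claude}
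\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a monotone submodular function over the common independent sets of two matroids. The best known approximation ratio for this problem has been $1/2-\eps$ since [Lee-Sviridenko-Vondr\'ak APPROX'09], even for bipartite matchings. We show that $1/2$ is not the answer, by giving a deterministic polynomial-time $(1/2+10^{-7})$-approximation in the value oracle model. The same guarantee holds for all $2$-exchange systems, which include matchings and $b$-matchings in general graphs.

\medskip

Our algorithm, \emph{aging local search}, remembers when each element entered the solution, and follows a potential that changes over time. We show that unless the solution is already good, its oldest elements become redundant. Alternating paths can then be cut at these elements almost for free, and the resulting pieces destroy less value than the paths did. For non-monotone objectives, the same exchanges combined with known guidance techniques improve the ratio from $1/4-\eps$ to $1-1/\sqrt2-\eps\approx 0.292$.
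\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

The approximability of monotone submodular maximization over one matroid is settled.\footnote{A function $f:2^E\to\R_+$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T\subseteq E$. It is \emph{monotone} if $f(S)\le f(T)$ whenever $S\subseteq T$.}
No efficient algorithm beats $1-1/e$ \cite{NW78,Fei98}, and this ratio is reached by continuous greedy \cite{CCPV11}, by non-oblivious local search \cite{FW14,BF24}, and by the recent cutting plane method of Buchbinder, Naor and Wajc \cite{BNW25}. That method solves the \emph{fractional} problem over any separable polytope, and its authors ask for optimal low-recourse algorithms under richer constraints. However, one step beyond a single matroid, the optimal integral guarantee is unknown even for a static input. This step is the subject of our paper.

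\begin{wrapper}
\textbf{The Submodular Matroid Intersection Problem:}\\
The input consists of independence oracles for two matroids $(E,\calI_1)$ and $(E,\calI_2)$, and a value oracle for a monotone submodular function $f:2^E\to\R_+$. The feasible sets are $\calI=\calI_1\cap\calI_2$. An algorithm is \emph{$\alpha$-approximate} if it outputs $S\in\calI$ with $\E[f(S)]\ge\alpha\cdot\max_{O\in\calI}f(O)$.
\end{wrapper}

Two special cases illustrate the problem.

\paragraph{Submodular matching:}
Workers are matched to tasks. Each matched pair serves a set of clients that depends on both the worker and the task, and we wish to serve as many clients as possible. This is a coverage objective over two partition matroids.

\paragraph{Submodular branchings:}
We select a directed forest in a network, with at most one arc entering each node, so as to maximize the information gathered along the selected arcs. Here a graphic matroid is intersected with a partition matroid.

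\medskip
The greedy algorithm is $1/3$-approximate for two matroids \cite{FNW78}. Local search along long alternating paths is $(1/2-\eps)$-approximate. This was shown for partition matroids by Lee, Mirrokni, Nagarajan and Sviridenko \cite{LMNS10}, for arbitrary matroids by Lee, Sviridenko and Vondr\'ak \cite{LSV10}, and for $2$-exchange systems, such as matchings in general graphs, by Feldman, Naor, Schwartz and Ward \cite{FNSW11}. To our knowledge, no better ratio is known even for bipartite matchings. For one matroid, the step from $1/2$ to $1-1/e$ can be made by rounding a fractional solution without loss, and no such rounding exists for two. This leaves a basic question: \emph{is $1/2$ the best ratio attainable in polynomial time?}

\subsection{Our Main Results}

We answer this question in the negative.

\begin{thm}\label{thm:main}
There is a deterministic polynomial-time $(1/2+10^{-7})$-approximate algorithm for maximizing a non-negative monotone submodular function over the intersection of two matroids, or over any $2$-exchange system. It uses only value and independence oracles.
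\end{thm}

The gain is small, and the exponent of the running time is a very large constant, since we enumerate exchanges of constant size as in \cite{LSV10}. We have not optimized either. The point of the theorem is that no hardness result at $1/2$ exists.

Theorem~\ref{thm:main} cannot be obtained by comparing against the relaxation used in \cite{BNW25}. That relaxation maximizes Wolsey's coverage extension \cite{Wol82,Von07},
\[
f^*(\vec x)=\min_{T\subseteq E}\Big(f(T)+\sum_{e\in E}\big(f(T\cup\{e\})-f(T)\big)\,x_e\Big),
\]
over the convex hull of $\calI$. A four-cycle shows the following (Appendix~\ref{app:gap}).

\begin{obs}\label{obs:gap}
There are a bipartite graph, a coverage function $f$ on its edges and a fractional matching $\vec x$ such that every matching has value at most $f^*(\vec x)/2$.
\end{obs}

For non-monotone objectives, the best ratio we are aware of is $1/4-\eps$ \cite{LSV10,FNSW11}. Combining our exchanges with the guidance technique of \cite{EN16,BF19} improves this as well.

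\begin{thm}\label{thm:nonmonotone}
For any fixed $\eps>0$, there is a randomized polynomial-time $(1-1/\sqrt2-\eps)$-approximate algorithm for maximizing a non-negative submodular function over the intersection of two matroids, or over any $2$-exchange system.
\end{thm}

\subsection{Technical Overview}\label{sec:overview}

This overview is informal. Think of a coverage function on the edges of a graph, with an optimal matching $O$ of value $1$ and a current matching $S$.

\smallskip\noindent\textbf{Where one half comes from.}
The set $S\oplus O$ consists of alternating paths and cycles. Imagine swapping along each of them at rate $1$. A point covered by $O$ then gains a covering edge at rate $1$, and each edge of $S$ leaves at rate $1$. If the edges covering a point left independently, the point would be covered a $1-1/e$ fraction of the time, as happens for one matroid. But they may lie on the same path and leave together. In that case the point is covered only half of the time, and covering it several times does not help.

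\smallskip\noindent\textbf{Cutting paths.}
We may cut the paths at any set $C\subseteq S$, and swap along the pieces instead. An edge of $C$ then belongs to two pieces, so we pay twice for value covered only by $C$. In return, each piece contains at most two edges of $C$. Hence a point covered by \emph{three} edges of $C$ survives every swap. We therefore want a set $C$ that covers much value three times, and little value that the rest of $S$ misses.

\smallskip\noindent\textbf{Aging.}
Such a set can be found by waiting. Mark all current edges as old, and keep swapping for time $\ln(1/b)$. If covering edges always leave together, then a $b$ fraction of the triply covered points keep their old edges. On the other hand, a point is covered only by old edges if it neither lost these edges nor gained a new one, and this happens to a $b^2$ fraction of the points. So the benefit of cutting at the old edges is linear in $b$, while the cost is quadratic.

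\smallskip\noindent\textbf{General submodular functions.}
A submodular function has no points, so we need a substitute for triple coverage. We first color new elements red or blue. Each color class reaches value $1/3$ while their union $K$ has value about $1/2$, so the two classes overlap. A later class $M$ then makes most of $K$ redundant. Writing $R$ and $B$ for the color classes, the quantity
\[
f(K)-f(K\mid R)-f(K\mid B)-f(K\mid M)
\]
plays the role of the triply covered value (Proposition~\ref{prop:key}). To show that it is positive we need both lower and upper bounds on values of $f$. The lower bounds come from Wolsey's inequalities, applied to whole pieces rather than to single elements. The upper bounds come from assuming that the algorithm has not yet succeeded. Together these give six linear differential inequalities, and the algorithm greedily follows a time-dependent combination of them.

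\subsection{Further Related Work}

\paragraph{Multiple Matroids.}
For $k\ge2$ matroids, the ratio of \cite{LSV10} is $1/k-\eps$. Feldman and Ward \cite{FW26} recently obtained $1/(0.819k+O(\sqrt k))$, which is an improvement for large $k$. Contention resolution schemes \cite{CVZ14,BZ22} apply to many constraints, but give ratios below $1/2$ for ours. Submodular matching has also been studied in streams \cite{CK15,LW21}, with competitive recourse \cite{FKLS26}, and over perfect matchings and common bases \cite{CRSVZ26}.

\paragraph{Origins of Our Tools.}
The case $C=\emptyset$ of our exchange lemma (Lemma~\ref{lem:exchange}) is essentially due to \cite{LSV10,FNSW11}; see also \cite{CVZ11}. Local search on an auxiliary potential was brought to submodular maximization by Filmus and Ward \cite{FW14}. Potentials defined on labeled elements appear in \cite{BF24}, and swaps guided by a time-dependent potential appear in \cite{GKSS26}, both for one matroid. Turning Wolsey's inequalities into a differential inequality follows \cite{Von07,BNW25}. What is new here is the choice of cuts by age, and the inequality showing that these cuts pay off.

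\section{Main Technical Background}\label{sec:prelims}

Let $n=|E|$ and $f(A\mid T)=f(A\cup T)-f(T)$. If $f$ is monotone and submodular, then so is $f(\cdot\mid T)$, and $f(A\mid T)$ is non-increasing in $T$ for every $A$, even when $A$ meets $T$. A function is \emph{supermodular} if its negation is submodular. We write $\one_T$ for the indicator vector of $T$.

\paragraph{The Lov\'asz Extension.}
We bound weighted sums of function values using the following extension.

\begin{Def}
For $g:2^X\to\R$ with $g(\emptyset)=0$ and $\vec c\in\R_+^X$, let
\[
\widehat g(\vec c)=\int_0^\infty g(\{e\mid c_e>\theta\})\,d\theta .
\]
\end{Def}

Clearly $\widehat g(a\one_T)=a\,g(T)$ for $a\ge0$, and $\widehat g$ is monotone whenever $g$ is.

\begin{fact}[\cite{Lov83}]\label{fact:lovasz}
If $g$ is submodular, then $\widehat g(\vec c+\vec c')\le\widehat g(\vec c)+\widehat g(\vec c')$. In particular, for weights $\rho_k\ge0$,
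\[
\sum_k\rho_k\,g(T_k)\ \ge\ \widehat g\Big(\sum_k\rho_k\one_{T_k}\Big).
\]
If $g$ is supermodular, then both inequalities are reversed.
\end{fact}

\paragraph{Matroids and Exchange Systems.}
We use two classical theorems; see \cite{Sch03}. The first is usually stated for $|S|=|O|$, and the version below follows by padding the smaller set with new coloops.

\begin{fact}[\cite{Bru69}]\label{fact:brualdi}
Let $S$ and $O$ be independent in a matroid. Then there are pairwise disjoint sets $N(o)\subseteq S\setminus O$ of size at most one, for $o\in O\setminus S$, such that each $(S\setminus N(o))\cup\{o\}$ is independent.
\end{fact}

\begin{fact}[\cite{Edm70}]\label{fact:edmonds}
A vector lying in the independent set polytopes of two matroids is a convex combination of indicator vectors of common independent sets.
\end{fact}

\begin{Def}[\cite{FNSW11}]\label{def:exchange}
A down-closed family $\calI$ is a \emph{$2$-exchange system} if for all $S,O\in\calI$ there are sets $N(o)\subseteq S\setminus O$, for $o\in O\setminus S$, with the following properties. Each set has size at most two, each element lies in at most two of the sets, and $\big(S\setminus\bigcup_{o\in A}N(o)\big)\cup A\in\calI$ for every $A\subseteq O\setminus S$.
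\end{Def}

Matchings and $b$-matchings in any graph form $2$-exchange systems \cite{FNSW11}. From now on, $\calI$ is either the intersection of two matroids or a $2$-exchange system.

\section{Cutting Alternating Paths}\label{sec:cutting}

In this section we construct the exchanges used in the analysis, and bound the value that they add and remove. Fix $\eps\in(0,1)$ and let $\ell=\lceil2/\eps\rceil$.

\begin{Def}
A \emph{swap} for $S\in\calI$ is a pair $(A,D)$ of sets of size at most $\ell+2$, such that $D\subseteq S$, $A\cap(S\setminus D)=\emptyset$ and $(S\setminus D)\cup A\in\calI$. Given \emph{rates} $\rho(A,D)\ge0$ on the swaps, an element $e$ is \emph{added} at rate $\sum_{(A,D):\,e\in A}\rho(A,D)$ and \emph{removed} at rate $\sum_{(A,D):\,e\in D}\rho(A,D)$.
\end{Def}

There are $n^{O(\ell)}$ swaps. These include the \emph{trivial} swaps $(\{e\},\{e\})$ for $e\in S$, which will serve to reset the age of $e$. We abbreviate $\sum_{(A,D)}\rho(A,D)\,[\cdots]$ as $\sum\rho\,[\cdots]$.

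\begin{lem}[Exchange with prescribed cuts]\label{lem:exchange}
Let $S,O\in\calI$ and $C\subseteq S$. There are rates on the swaps for $S$, with sum at most $n$, that satisfy:
\begin{enumerate}[label=(P\arabic*)]
\item\label{p:add} \textbf{(Additions)} Each element of $O$ is added at rate exactly $1$, and no other element is added.
\item\label{p:remove} \textbf{(Removals)} Each element of $S\setminus C$ is removed at rate at most $1+\eps$, and each element of $C$ at rate at most $2$.
\item\label{p:two} \textbf{(Cuts)} Each swap of positive rate has $|D\cap C|\le2$.
\end{enumerate}
Moreover, elements of $S\cap O$ occur only in trivial swaps.
\end{lem}

\begin{proof}
Give rate $1$ to the trivial swap of each element of $S\cap O$. For a $2$-exchange system, let $N(o)$ be as in Definition~\ref{def:exchange}. For two matroids, let $N(o)=N_1(o)\cup N_2(o)$, where $N_i$ is given by Fact~\ref{fact:brualdi} for the $i$th matroid. Join each $o\in O\setminus S$ to the elements of $N(o)$. This gives a bipartite graph $H$ on $S\oplus O$ of maximum degree two, so its components are paths and cycles.

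We choose a random set $C'\subseteq S\setminus O$, starting from $C\setminus O$. Consider a component with $k>\ell$ elements of $S$, and number these elements consecutively modulo $k$. Pick $i$ uniformly modulo $k$, and add to $C'$ the elements numbered $i+j\ell$ for $0\le j<\lceil k/\ell\rceil$. Each element is added with probability at most $\lceil k/\ell\rceil/k\le2/\ell\le\eps$. Every component of $H-C'$ has at most $\ell$ elements of $S$.

Each component of $H-C'$ that meets $O$ defines a \emph{piece} $(A,D)$, where $A$ is its set of elements from $O$ and $D=\bigcup_{o\in A}N(o)$. At most two edges of $H$ leave the component, so $|D\cap C'|\le2$ and $|A|,|D|\le\ell+2$. Each element of $O\setminus S$ lies in exactly one piece. Each element of $S\setminus O$ lies in at most one piece if it is outside $C'$, and in at most two otherwise.

For a $2$-exchange system each piece is a swap, and we give it rate $1$. For two matroids a piece may be infeasible, so consider
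\[
\vec x=\one_S+\frac{\one_A-\one_D}{|A|}\ \ge\ \vec 0 .
\]
For $i=1,2$, this vector is dominated by the average over $o\in A$ of the indicator vectors of $(S\setminus N_i(o))\cup\{o\}$. Thus $\vec x$ lies in both matroid polytopes. By Fact~\ref{fact:edmonds}, it is a convex combination $\sum_j\pi_j\one_{S_j}$ with $S_j\in\calI$. Since $\vec x$ is one on $S\setminus D$ and zero outside $S\cup A$, we have $S_j=(S\setminus D_j)\cup A_j$ with $A_j\subseteq A$ and $D_j\subseteq D$. Give the swap $(A_j,D_j)$ rate $|A|\pi_j$. Together these swaps add each element of $A$ at rate $1$, remove each element of $D$ at rate $1$, and have total rate $|A|$.

Summing over the pieces and averaging over $C'$ proves the lemma.
\end{proof}

For the rest of this section, $f$ is monotone and submodular, with $f(\emptyset)=0$ and $f(O)=1$. Fix the rates of Lemma~\ref{lem:exchange}, and let $\vec c\in\R_+^S$ be the vector of removal rates. Fact~\ref{fact:lovasz} and \ref{p:add} give Wolsey's inequality for swaps: for every $T\subseteq E$,
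\begin{equation}\label{eq:gain}
\sum\rho\,f(A\mid T)\ \ge\ f(O\mid T)\ \ge\ 1-f(T).
\end{equation}
For a monotone submodular $g:2^S\to\R_+$ with $g(\emptyset)=0$, define the \emph{loss} $\lambda_g(D)=g(S)-g(S\setminus D)$. It is monotone and supermodular. By \ref{p:remove} we have $\vec c\le(1+\eps)\one_S+\one_C$, and so
\begin{equation}\label{eq:loss}
\sum\rho\,\lambda_g(D)\ \le\ \widehat\lambda_g(\vec c)\ \le\ (1+\eps)\,g(S)+\lambda_g(C).
\end{equation}
These two inequalities control the marginal value of one part of $S$ given another.

\begin{lem}\label{lem:drift}
Let $U,W\subseteq S$ be disjoint, and let $\Lambda=(1+\eps)f(U\mid W)+f\big(U\mid(U\setminus C)\cup W\big)$. Then
\begin{align}
\sum\rho\,\big[f(U\setminus D\mid W\setminus D)-f(U\mid W)\big]&\ \ge\ -\Lambda,\label{eq:decay}\\
\sum\rho\,\big[f((U\setminus D)\cup A\mid W\setminus D)-f(U\mid W)\big]&\ \ge\ 1-f(U\cup W)-\Lambda.\label{eq:grow}
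\end{align}
\end{lem}

\begin{proof}
Replacing $W\setminus D$ by $W$ can only decrease the left-hand sides. After this replacement, \eqref{eq:decay} is \eqref{eq:loss} for $g(X)=f(X\cap U\mid W)$. For \eqref{eq:grow}, we also use
\[
f((U\setminus D)\cup A\mid W)\ \ge\ f(U\setminus D\mid W)+f(A\mid U\cup W)
\]
together with \eqref{eq:gain} for $T=U\cup W$.
\end{proof}

Taking $U=S$ and $W=C=\emptyset$ in \eqref{eq:grow} shows that $f(S)$ can grow at rate $1-(2+\eps)f(S)$, which recovers the known ratio. To go further we use \ref{p:two}.

\begin{wrapper}
\begin{prop}[Three old classes]\label{prop:key}
Partition $C$ into sets $R$, $B$ and $M$, and let $K=R\cup B$ and $Y=S\setminus C$. Then
\[
\sum\rho\,\lambda_f(D)\ \le\ (1+\eps)\big[f(S\mid K)+f(K\mid R)+f(K\mid B)+f(K\mid M)\big]+2f(S\mid Y).
\]
\end{prop}
\end{wrapper}

\begin{proof}
By \ref{p:two}, every swap of positive rate removes nothing from at least one class $X\in\{R,B,M\}$. Assign the swap to one such class, and let $\vec c^X$ be the vector of removal rates of the swaps assigned to $X$. Then $\vec c^X$ vanishes on $X$, and $\sum_X\vec c^X=\vec c$.

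Split $\vec c^X=\vec u^X+\vec v^X$, where $u^X_e=\min\{c^X_e,1+\eps\}$. By Fact~\ref{fact:lovasz}, and splitting the integral that defines $\widehat\lambda_f$ at $\theta=1+\eps$,
\begin{equation}\label{eq:split}
\sum\rho\,\lambda_f(D)\ \le\ \sum_X\widehat\lambda_f(\vec c^X)\ =\ \sum_X\widehat\lambda_f(\vec u^X)+\sum_X\widehat\lambda_f(\vec v^X).
\end{equation}
By \ref{p:remove}, we have $\sum_X\vec v^X\le\one_C$. Hence the last sum is at most $\lambda_f(C)=f(S\mid Y)$.

For the other sum, let $g=f(\cdot\mid K)$. If $T\subseteq S$ is disjoint from $X$, then $X\subseteq S\setminus T$, and therefore
\[
\lambda_f(T)=\big[f(S)-f((S\setminus T)\cup K)\big]+f(K\mid S\setminus T)\ \le\ \lambda_g(T)+f(K\mid X).
\]
Every level set of $\vec u^X$ is disjoint from $X$. Integrating over $\theta\in[0,1+\eps]$ gives
\[
\widehat\lambda_f(\vec u^X)\ \le\ \widehat\lambda_g(\vec u^X)+(1+\eps)f(K\mid X).
\]
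Finally, since $\sum_X\vec u^X\le\vec c$, Fact~\ref{fact:lovasz} and \eqref{eq:loss} yield
\[
\sum_X\widehat\lambda_g(\vec u^X)\ \le\ \widehat\lambda_g(\vec c)\ \le\ (1+\eps)f(S\mid K)+f(S\mid Y\cup K)\ \le\ (1+\eps)f(S\mid K)+f(S\mid Y).
\]
Substituting these bounds into \eqref{eq:split} completes the proof.
\end{proof}

\section{Aging Local Search}\label{sec:aging}

In this section we prove Theorem~\ref{thm:main}. Let $\delta=10^{-7}$ and $\eps=10^{-10}$, and let $O$ be an optimal solution. We may assume $f(\emptyset)=0$, since an approximation for $f-f(\emptyset)$ is also one for $f$. If $f(O)=0$ there is nothing to prove. Otherwise we scale so that $f(O)=1$. Scaling does not affect the algorithm's choices, so it need not know $f(O)$.

\paragraph{Labels and Statistics.}
A \emph{labeled solution} $\sigma$ is a set $S\in\calI$ partitioned into four classes: red $R$, blue $B$, middle $M$ and young $Y$. As before, $K=R\cup B$. We track the vector $\vec z(\sigma)=(s,r,m,y,p,q)$, where
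\begin{gather*}
s=f(S),\qquad r=f(R)+f(B),\qquad m=f(M),\qquad y=f(Y),\\
p=f(M\cup Y\mid K),\qquad q=f(Y\mid K\cup M).
\end{gather*}

\paragraph{Phases.}
Time is divided into the four phases of Table~\ref{tab:phases}, of total length $\tau<27$. A \emph{move} consists of a swap $(A,D)$, possibly empty, and a label allowed in the current phase. It deletes the elements of $D$ from their classes, and then inserts all of $A$ into the class of that label.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ccccc}
\toprule
Phase & I & II & III & IV\\
\midrule
Length & $20$ & $\ln 6$ & $\ln 144$ & $1/200$\\
Allowed labels & $R$ or $B$ & $M$ & $Y$ & $Y$\\
\midrule
$s'$ & $1-2s$ & $1-2s$ & $1-2s$ & $1-6s+r+m+2y+p+q$\\
$r'$ & $1-\frac32r$ & $-r$ & $-r$ & $-2r$\\
$m'$ & $0$ & $1-2m$ & $-m$ & $-2m$\\
$y'$ & $0$ & $0$ & $1-2y$ & $1-2y$\\
$p'$ & $0$ & $\frac12-\delta-p$ & $\frac12-\delta-p$ & $y-2\delta-p$\\
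$q'$ & $0$ & $0$ & $\frac12-\delta-q$ & $\frac12-\delta-q$\\
\bottomrule
\end{tabular}
\caption{The phases, and the rates at which the statistics can be made to change.}\label{tab:phases}
\end{table}

Each column of the table defines an affine map $\vec z\mapsto L\vec z+\vec d$. Each matrix $L$ has non-negative off-diagonal entries, diagonal entries at least $-6$, and non-positive row sums.

We discretize time into $N=\lfloor\tau/h\rfloor$ steps of length $h=1/(n+n_0)$, where $n_0$ is a sufficiently large absolute constant. Step $t$ belongs to the phase containing time $th$, and $L_t,\vec d_t$ denote the matrix and vector of that phase. Each matrix $I+hL_t$ is then non-negative, with row sums at most one.

\begin{algorithm}[H]
\caption{Aging Local Search}\label{alg:aging}
\begin{algorithmic}[1]
\State Set $\vec w_N\gets(1,0,0,0,0,0)$, and $\vec w_t\gets(I+hL_t)^\top\vec w_{t+1}$ for $t=N-1,\dots,0$.
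\State Let $\sigma_0$ be the empty labeled solution.
\For{$t=0,\dots,N-1$}
\State Let $\sigma_{t+1}$ maximize $\langle\vec w_{t+1},\vec z(\sigma)\rangle$ over all $\sigma$ reachable from $\sigma_t$ by one move.
\EndFor
\State \textbf{Return} the most valuable of the sets underlying $\sigma_0,\dots,\sigma_N$.
\end{algorithmic}
\end{algorithm}

The analysis has two parts. First, a single random move attains all six rates simultaneously, unless the current solution is already good enough.

\begin{lem}\label{lem:step}
Let $\sigma$ be a labeled solution held at step $t$, with $f(S)\le1/2+\delta$. Then there is a random move whose outcome $\sigma'$ satisfies, in every coordinate,
\[
\E[\vec z(\sigma')]\ \ge\ (I+hL_t)\,\vec z(\sigma)+h\,(\vec d_t-4\eps\one).
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:exchange}, with $C=\emptyset$ in phases I--III and $C=K\cup M$ in phase IV. Choose the swap $(A,D)$ with probability $h\rho(A,D)$, and the empty swap with the remaining probability. This is possible since $hn\le1$. In phase I, choose the label by an independent fair coin. By the \emph{drift} of a statistic we mean its expected change divided by $h$. All values and marginal values of subsets of $S$ lie in $[0,1]$, which bounds the terms involving $\eps$ below.

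\smallskip\noindent\textbf{Phases I--III.}
Here $\Lambda\le f(U\mid W)+\eps$ in Lemma~\ref{lem:drift}. The entries $0$ in the table belong to statistics that are identically zero during that phase. The other entries are obtained as follows.
\begin{itemize}
\item Let $U$ be a set that receives all new elements. By \eqref{eq:grow} with $W=\emptyset$, the drift of $f(U)$ is at least $1-2f(U)-\eps$. This covers $s$ in all three phases, $m$ in phase II, and $y$ in phase III.
\item Let $U$ be a class that receives no new elements. By \eqref{eq:decay}, the drift of $f(U)$ is at least $-f(U)-\eps$. This covers $r$ in phases II and III, and $m$ in phase III.
\item In phase I, averaging the last two bounds shows that $f(R)$ has drift at least $\frac12-\frac32f(R)-\eps$. The same holds for $B$, so $r$ has drift at least $1-\frac32r-2\eps$.
\item For $p$ in phases II and III, apply \eqref{eq:grow} with $U=M\cup Y$ and $W=K$. The drift is at least $1-s-p-\eps\ge\frac12-\delta-p-\eps$. For $q$ in phase III, take $U=Y$ and $W=K\cup M$ instead.
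\end{itemize}

\noindent\textbf{Phase IV.}
We now account for the second term of $\Lambda$. It vanishes for $U=Y$, so the bounds for $y$ and $q$ are as in phase III. It equals $f(U)$ for $U\in\{R,B,M\}$ and $W=\emptyset$, so $r$ and $m$ have drifts at least $-2r-2\eps$ and $-2m-\eps$. For $p$ it equals $f(S\mid Y\cup K)\le s-y$, so $p$ has drift at least
\[
1-s-p-(s-y)-\eps\ \ge\ y-2\delta-p-\eps .
\]

For $s$ we use Proposition~\ref{prop:key}. Since $f(K)=s-p$ and $f(K\cup M)=s-q$, the bracket in that proposition equals
\[
p+\big(2(s-p)-r\big)+(s-q-m)\ =\ 3s-r-m-p-q\ \le\ 3 .
\]
Also, $f((S\setminus D)\cup A)\ge f(S)-\lambda_f(D)+f(A\mid S)$. By \eqref{eq:gain}, the drift of $s$ is therefore at least
\[
(1-s)-(3s-r-m-p-q)-3\eps-2(s-y)\ =\ 1-6s+r+m+2y+p+q-3\eps.\qedhere
\]
\end{proof}

Second, following these rates carries $s$ past $1/2+\delta$.

\begin{lem}\label{lem:ode}
The solution of the differential equations of Table~\ref{tab:phases} that starts at $\vec 0$ has $s\ge1/2+1.3\cdot10^{-7}$ at time $\tau$.
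\end{lem}

\begin{proof}
Let $a=1/6$ and $b=1/144$. In phases I--III the equations are decoupled. Solving them, we find that at the start of phase IV we have $s\ge\frac12-e^{-40}$ and
\begin{gather*}
r=\tfrac23(1-e^{-30})\,ab,\qquad m=\tfrac12(1-a^2)\,b,\qquad y=\tfrac12(1-b^2),\\
p=(\tfrac12-\delta)(1-ab),\qquad q=(\tfrac12-\delta)(1-b).
\end{gather*}
From now on, measure time $t$ from the start of phase IV. Let $G=r+m+2y+p+q-2$, so that
\begin{equation}\label{eq:harvest}
s'=-6(s-\tfrac12)+G .
\end{equation}
Using $ab/6-a^2b/2=b/72=2b^2$ and $b^2=1/20736$, we get
\[
G(0)\ \ge\ \frac{ab}6-\frac{a^2b}2-b^2-2\delta-e^{-30}\ =\ \frac1{20736}-2\delta-e^{-30}\ \ge\ 4.8\cdot10^{-5}.
\]

During phase IV, $y$ and $q$ increase, since they start below $\frac12$ and $\frac12-\delta$ respectively. The statistic $p$ increases too. Indeed, $p'(0)\ge(ab-b^2)/2-2\delta>0$, and $p''=y'-p'\ge-p'$ keeps $p'$ positive. Finally, $r+m$ decreases at rate at most $2(r(0)+m(0))\le43b/36\le0.0083$. Hence, for $t\le1/200$,
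\[
G(t)\ \ge\ 4.8\cdot10^{-5}-0.0083\,t\ >\ 0 .
\]
This lower bound integrates over the phase to $1.3625\cdot10^{-7}$. By \eqref{eq:harvest},
\[
s(\tfrac1{200})-\tfrac12\ \ge\ -e^{-40}+e^{-6/200}\int_0^{1/200}G(t)\,dt\ \ge\ -e^{-40}+0.97\cdot1.3625\cdot10^{-7}\ \ge\ 1.3\cdot10^{-7}.\qedhere
\]
\end{proof}

We now combine the two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:aging} makes $N=O(n)$ steps and examines $n^{O(\ell)}$ moves in each. Its weights are rationals with $O(n\log n)$ bits. So it runs in polynomial time.

Suppose for contradiction that all of $\sigma_0,\dots,\sigma_N$ have value less than $1/2+\delta$. Define
\[
\bar{\vec z}_0=\vec 0,\qquad \bar{\vec z}_{t+1}=(I+hL_t)\,\bar{\vec z}_t+h\,(\vec d_t-4\eps\one).
\]
The vectors $\vec w_t$ are non-negative, and the chosen move does at least as well as the random move of Lemma~\ref{lem:step}. Therefore
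\[
\big\langle\vec w_{t+1},\,\vec z(\sigma_{t+1})-\bar{\vec z}_{t+1}\big\rangle\ \ge\ \big\langle\vec w_{t+1},\,(I+hL_t)(\vec z(\sigma_t)-\bar{\vec z}_t)\big\rangle\ =\ \big\langle\vec w_t,\,\vec z(\sigma_t)-\bar{\vec z}_t\big\rangle .
\]
The last expression is zero for $t=0$. By the choice of $\vec w_N$, the value of $\sigma_N$ is thus at least the first coordinate of $\bar{\vec z}_N$.

The recursion for $\bar{\vec z}_t$ is Euler's scheme for the equations of Table~\ref{tab:phases}, perturbed by $4\eps h$ per step. The exact solution satisfies the unperturbed recursion with error $O(h^2)$ per step, except for error $O(h)$ at the three phase boundaries. The hidden constants are absolute. Since $\|I+hL_t\|_{\infty\to\infty}\le1$, these errors at most add up. So $\bar{\vec z}_N$ is within $108\eps+O(h)$ of the exact solution at time $\tau$, in every coordinate. For large $n_0$ this distance is at most $2\cdot10^{-8}$. By Lemma~\ref{lem:ode}, the value of $\sigma_N$ is then at least $1/2+1.1\cdot10^{-7}$, a contradiction.
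\end{proof}

\begin{rem}[Low recourse]
Suppose that the $n$ elements arrive one at a time, and that the non-zero values of $f$ lie in $[1,\Delta]$ with $\Delta\ge2$. As in \cite[Appendix B]{BNW25}, we can rerun the algorithm after each arrival, and adopt its output only when this improves the value by more than a $1+\delta/2$ factor. There are $O(\log\Delta)$ adoptions, each changing at most $n$ elements. This maintains a $(1/2+\delta/2)$-approximation with amortized recourse $O(\log\Delta)$.
\end{rem}

\section{Another Application: Non-Monotone Objectives}\label{sec:nonmonotone}

In this section we prove Theorem~\ref{thm:nonmonotone}. Here $f$ is non-negative and submodular, and $O$ is optimal with $f(O)=1$. We first compute a local optimum $Z$, and then run a random sequence of swaps that initially avoids $Z$. This form of guidance was developed for continuous greedy \cite{EN16,BF19} and later for random greedy \cite{CNPK24}, and the bounds \eqref{eq:first} and \eqref{eq:second} below follow \cite{BF19}. Swaps let us apply it with no rounding step.

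\begin{lem}\label{lem:nonmonotone}
For $S,O'\in\calI$, there are rates of sum at most $3n$ on swaps with $A\subseteq O'\setminus S$, such that each element is added at rate at most $1$, and
\[
\sum\rho\,\big[f((S\setminus D)\cup A)-f(S)\big]\ \ge\ f(S\cup O')+f(S\cap O')-(2+\eps)f(S).
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:exchange} to $S$ and $O'$ with $C=\emptyset$, and discard the trivial swaps. Add deletions $(\emptyset,\{e\})$ until each element of $S\setminus O'$ is removed at rate exactly $1+\eps$. Since $A\cap S=\emptyset$, the gain of a swap is at least $f(A\mid S)-[f(S)-f(S\setminus D)]$. By Fact~\ref{fact:lovasz}, the first terms sum to at least $f(S\cup O')-f(S)$, and the brackets sum to at most $(1+\eps)(f(S)-f(S\cap O'))$. The lemma follows, as $f(S\cap O')\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonmonotone}]
It suffices to obtain the ratio $1-1/\sqrt2-O(\eps)$.

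\paragraph{The local optimum.}
Start from the best feasible set of size at most one, whose value is at least $1/n$. Apply swaps as long as they increase the value by more than a $1+\eps/n$ factor. After $O(\eps^{-1}n\log n)$ swaps this ends at a set $Z$. Let $u=f(Z\cup O)$ and $v=f(Z\cap O)$. By Lemma~\ref{lem:nonmonotone},
\begin{equation}\label{eq:localopt}
u+v\ \le\ (2+4\eps)f(Z).
\end{equation}

\paragraph{The guided process.}
Let $a=\sqrt2-1$, $b=1/\sqrt2$ and $h=\eps/(3n)$. Starting from $S=\emptyset$, run two stages of lengths $\ln(1/a)$ and $\ln(1/b)$, in steps of length $h$. In each step, solve a linear program for rates on the swaps with $A\cap S=\emptyset$. It maximizes $\sum\rho\,[f((S\setminus D)\cup A)-f(S)]$, subject to the rates summing to at most $3n$ and each element being added at rate at most $1$. In the first stage it also forbids adding elements of $Z$. Then apply the swap $(A,D)$ with probability $h\rho(A,D)$, and do nothing with the remaining probability. At the end, output the better of $S$ and $Z$.

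Let $x_e=\Pr[e\in S]$ and $T_\theta=\{e\mid x_e>\theta\}$. If $e$ has been allowed to enter for time $t$, then $x_e\le1-(1-h)^{t/h}=1-e^{-t}+O(h)$. By Fact~\ref{fact:lovasz}, for every fixed set $O'$,
\[
\E[f(S\cup O')]\ \ge\ \int_0^1f(T_\theta\cup O')\,d\theta .
\]
Let $O'$ be $O\setminus Z$ or $O$. If $T_\theta\cap Z=\emptyset$, then $(T_\theta\cup O')\cap(Z\cup O)=O'$, and so submodularity and non-negativity give $f(T_\theta\cup O')\ge f(O')-u$. Similarly, $f(O\setminus Z)\ge1-v$.

At time $t$ of the first stage, every $T_\theta$ avoids $Z$, and $T_\theta$ is empty for $\theta\ge1-e^{-t}+O(h)$. Hence
\begin{equation}\label{eq:first}
\E[f(S\cup(O\setminus Z))]\ \ge\ 1-v-(1-e^{-t})\,u-O(h).
\end{equation}
At time $t$ into the second stage, $T_\theta$ avoids $Z$ for $\theta\ge1-e^{-t}+O(h)$, and is empty for $\theta\ge1-ae^{-t}+O(h)$. Hence
\begin{equation}\label{eq:second}
\E[f(S\cup O)]\ \ge\ e^{-t}\big(1-(1-a)u\big)-O(h).
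\end{equation}

\paragraph{Conclusion.}
Let $s=\E[f(S)]$. By Lemma~\ref{lem:nonmonotone}, each step increases $s$ by at least $h(\phi-2s-\eps)$, where $\phi$ is the right-hand side of \eqref{eq:first} or \eqref{eq:second}. Up to an error of $O(\eps)$, the value $s$ is thus at least the solution of $s'=\phi-2s$ with $s(0)=0$. After the first stage this solution is
\[
s_1=\tfrac12(1-v)(1-a^2)-\tfrac12u(1-a)^2,
\]
and after the second stage it is
\[
s_1b^2+\big(1-(1-a)u\big)(b-b^2)\ =\ (\sqrt2-1)\Big(1-\frac{u+v}2\Big).
\]
By \eqref{eq:localopt}, the expected value of the output is at least
\[
\max\big\{f(Z),\ (\sqrt2-1)(1-f(Z))\big\}-O(\eps)\ \ge\ 1-1/\sqrt2-O(\eps).\qedhere
\]
\end{proof}

\section{Summary and Open Questions}\label{sec:summary}

We showed that the ratios $1/2$ and $1/4$ of classical local search can both be beaten, for two matroids and for $2$-exchange systems.

\paragraph{Submodular maximization.}
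We do not determine the optimal monotone ratio, and the gap between $1/2+10^{-7}$ and $1-1/e$ is wide. Our labels depend only on age and color, and choosing cuts by the redundancy of individual elements may give much more. It would also be good to have a running time with a small exponent. For three matroids our proof does not apply, because the third matroid can force a swap to remove elements from all of the old classes.

\paragraph{Chasing submodular objectives.}
Our potential depends on $f$, whereas the rounding of \cite{BNW25} does not, and this is what lets their objective change over time. Can a ratio above $1/2$ be maintained over matchings with polylogarithmic competitive recourse? By Observation~\ref{obs:gap}, this would require more than rounding a point of high coverage extension.

\appendix
\section*{APPENDIX}
\section{The Gap of the Coverage Extension}\label{app:gap}

\begin{proof}[Proof of Observation~\ref{obs:gap}]
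Take a cycle of length four, with perfect matchings $P_1$ and $P_2$. Let $f(S)$ be the number of indices $i$ with $S\cap P_i\neq\emptyset$. Every matching is contained in $P_1$ or $P_2$, and so has value at most $1$. Let $x_e=1/2$ for every edge. For any set $T$, each $P_i$ contributes exactly $1$ to the expression defining $f^*(\vec x)$: through $f(T)$ if $T$ meets $P_i$, and through the marginals of its two edges otherwise. Thus $f^*(\vec x)=2$.
\end{proof}

\begin{thebibliography}{CRSVZ26}
\small

\bibitem[BF19]{BF19} N.~Buchbinder and M.~Feldman. Constrained submodular maximization via a nonsymmetric technique. \emph{Mathematics of Operations Research}, 44(3), 2019.

\bibitem[BF24]{BF24} N.~Buchbinder and M.~Feldman. Deterministic algorithm and faster algorithm for submodular maximization subject to a matroid constraint. In \emph{FOCS}, 2024.

\bibitem[BNW25]{BNW25} N.~Buchbinder, J.~Naor and D.~Wajc. Chasing submodular objectives, and submodular maximization via cutting planes. arXiv preprint, November 2025.

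\bibitem[Bru69]{Bru69} R.~A. Brualdi. Comments on bases in dependence structures. \emph{Bulletin of the Australian Mathematical Society}, 1(2), 1969.

\bibitem[BZ22]{BZ22} S.~Bruggmann and R.~Zenklusen. An optimal monotone contention resolution scheme for bipartite matchings via a polyhedral viewpoint. \emph{Mathematical Programming}, 191, 2022.

\bibitem[CCPV11]{CCPV11} G.~Calinescu, C.~Chekuri, M.~P\'al and J.~Vondr\'ak. Maximizing a monotone submodular function subject to a matroid constraint. \emph{SIAM Journal on Computing}, 40(6), 2011.

\bibitem[CK15]{CK15} A.~Chakrabarti and S.~Kale. Submodular maximization meets streaming: matchings, matroids, and more. \emph{Mathematical Programming}, 154, 2015.

\bibitem[CNPK24]{CNPK24} Y.~Chen, A.~Nath, C.~Peng and A.~Kuhnle. Discretely beyond $1/e$: guided combinatorial algorithms for submodular maximization. In \emph{NeurIPS}, 2024.

\bibitem[CRSVZ26]{CRSVZ26} C.~Chekuri, L.~Rohwedder, N.~Singer, J.~Vondr\'ak and R.~Zenklusen. Submodular maximization over bipartite perfect matchings and matroid intersection bases. arXiv:2609.21696, 2026.

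\bibitem[CVZ11]{CVZ11} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Multi-budgeted matchings and matroid intersection via dependent rounding. In \emph{SODA}, 2011.

\bibitem[CVZ14]{CVZ14} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. \emph{SIAM Journal on Computing}, 43(6), 2014.

\bibitem[Edm70]{Edm70} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.

\bibitem[EN16]{EN16} A.~Ene and H.~L. Nguyen. Constrained submodular maximization: beyond $1/e$. In \emph{FOCS}, 2016.

\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{Journal of the ACM}, 45(4), 1998.

\bibitem[FKLS26]{FKLS26} M.~Feldman, G.~Kehne, R.~Levin and S.~Sarkar. Dynamic contention resolution schemes. arXiv:2609.21993, 2026.

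\bibitem[FNSW11]{FNSW11} M.~Feldman, J.~Naor, R.~Schwartz and J.~Ward. Improved approximations for $k$-exchange systems. In \emph{ESA}, 2011.

\bibitem[FNW78]{FNW78} M.~L. Fisher, G.~L. Nemhauser and L.~A. Wolsey. An analysis of approximations for maximizing submodular set functions II. \emph{Mathematical Programming Study}, 8, 1978.

\bibitem[FW14]{FW14} Y.~Filmus and J.~Ward. Monotone submodular maximization over a matroid via non-oblivious local search. \emph{SIAM Journal on Computing}, 43(2), 2014.

\bibitem[FW26]{FW26} M.~Feldman and J.~Ward. Submodular maximization over a matroid $k$-intersection: multiplicative improvement over greedy. arXiv:2602.08473, 2026.

\bibitem[GKSS26]{GKSS26} A.~Ganz Rozenman, A.~Kulik, R.~Schwartz and M.~Singh. A Poisson process for submodular maximization. In \emph{STOC}, 2026.

\bibitem[LMNS10]{LMNS10} J.~Lee, V.~S. Mirrokni, V.~Nagarajan and M.~Sviridenko. Maximizing nonmonotone submodular functions under matroid or knapsack constraints. \emph{SIAM Journal on Discrete Mathematics}, 23(4), 2010.

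\bibitem[Lov83]{Lov83} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, 1983.

\bibitem[LSV10]{LSV10} J.~Lee, M.~Sviridenko and J.~Vondr\'ak. Submodular maximization over multiple matroids via generalized exchange properties. \emph{Mathematics of Operations Research}, 35(4), 2010. Preliminary version in \emph{APPROX}, 2009.

\bibitem[LW21]{LW21} R.~Levin and D.~Wajc. Streaming submodular matching meets the primal-dual method. In \emph{SODA}, 2021.

\bibitem[NW78]{NW78} G.~L. Nemhauser and L.~A. Wolsey. Best algorithms for approximating the maximum of a submodular set function. \emph{Mathematics of Operations Research}, 3(3), 1978.

\bibitem[Sch03]{Sch03} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem[Von07]{Von07} J.~Vondr\'ak. \emph{Submodularity in Combinatorial Optimization}. PhD thesis, Charles University, 2007.

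\bibitem[Wol82]{Wol82} L.~A. Wolsey. An analysis of the greedy algorithm for the submodular set covering problem. \emph{Combinatorica}, 2(4), 1982.

\end{thebibliography}

\end{document}
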